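# Drift at every starting point on abelian covers with unfolded cusps

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a connected non-compact simple Lie group with trivial centre, $\Lambda$ a lattice, and $X=\Lambda\backslash G$. Let $m$ be the Haar probability on $X$ and $o$ a base point. Distances come from a left-invariant Riemannian metric on $G$.

Let $\mu$ be a compactly supported probability on $G$ whose support generates a Zariski-dense group $\Gamma$. For independent $g_t$ of law $\mu$, put $w_n=g_1\cdots g_n$ and $x_n=xw_n$. Write $P$ for the Markov operator, $W_N$ for the union of the $\Gamma$-orbits with at most $N$ points, and $W=\bigcup_N W_N$.

For statements about drift, $\Lambda$ is torsion-free and $M=\Lambda\backslash G/K$ is a real or complex hyperbolic manifold with a $\mathbb Z^d$-cover $\hat M$. As in Bénard [B], take an equivariant map $\mathrm{ind}:\hat M\to\mathbb R^d$ that is bounded on a good fundamental domain. Two such maps differ by a bounded function. The drift cocycle is $\sigma(x,g)=\mathrm{ind}(\hat xg)-\mathrm{ind}(\hat x)$, where $\hat x$ lifts $x$. If $M$ is a surface, $E_C\subset\mathbb R^d$ is the span of the deck translations given by loops around the cusps. (The centre allowed in [B] plays no role.)

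### Previous results

Bénard proved that $\sigma(x,w_n)/n\to0$ almost surely for every $x\notin W$, **provided no cusp is unfolded** [B, Theorem 2.1]. With unfolded cusps he determined the drift only for **$m$-almost every** $x$ [B, Theorems 3.1 and 3.5]. In that case $\sigma$ is unbounded, so the Benoist–Quint equidistribution theorem does not apply to it.

The strongest later result I know for individual starting points is due to Bénard and He [BH1, BH2]. Put
$$\mathcal W(\nu,\nu')=\sup\{|\nu(f)-\nu'(f)|:\|f\|_\infty+\mathrm{Lip}f\le1\}.$$
Suppose that **$\Lambda$ is arithmetic, $\mu$ is finitely supported, and $\mathrm{Ad}\,\Gamma$ and $\mathrm{Ad}\,\Lambda$ have algebraic entries in a common basis**. Then [BH2, Theorem 1.3] gives $A$ such that, for all $x$ and $R\ge2$,
$$\mathcal W(\delta_xP^n,m)\le R^{-1}\quad\text{if}\quad n\ge A\log R+A\max\{|\log \mathrm{dist}(x,W_{R^A})|,\ \mathrm{dist}(x,o)\}.\tag{1}$$
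The first term of the maximum is omitted if $W_{R^A}=\emptyset$. They describe the removal of the arithmetic assumptions as a well-known open question. Even under those assumptions, (1) gives no useful rate at points extremely well approximated by finite orbits.

### New results

**Theorem A.** For every $\Lambda$, every $\mathbb Z^d$-cover, every $\mu$ as above, and **every** $x\notin W$, the following hold almost surely.

1. If $M$ is not a surface, then $\sigma(x,w_n)/n\to0$.
2. If $M$ is a surface, the set of accumulation points of $\sigma(x,w_n)/n$ is exactly $E_C$.

On a finite orbit the drift is given by Birkhoff's theorem and can be non-zero [B]. So Theorem A determines the drift at all points, in the full generality of [B].

The proof rests on two results for general $G$. Let $\mathbb K=\mathbb C$ if $G$ is a complex group and $\mathbb K=\mathbb R$ otherwise. View $G$ inside $SL_{\mathbb K}(\mathfrak g)$, and let $k=\mathbb Q(\mathrm{tr}\,\Lambda)$. By the rigidity theorems of Weil, Garland–Raghunathan and Margulis, $k$ is a number field unless $G=PSL_2(\mathbb R)$.

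**Theorem B.** If $k$ is a number field, in particular for every lattice in $G\neq PSL_2(\mathbb R)$, then (1) holds for every compactly supported Zariski-dense $\mu$.

**Theorem C.** If a Zariski-dense subgroup of $G$ has infinitely many finite orbits on $X$, then $\Lambda$ is arithmetic.

The constant in Theorem B is not effective. I do not prove Theorem B for Fuchsian lattices with a transcendental trace. For these I prove a weaker estimate, which suffices for Theorem A.

## 2. Tools

Constants $c,C>0$ may change from line to line.

**(T1) Benoist–Quint [BQ1, BQ2].** The ergodic stationary probabilities on $X$ are $m$ and the uniform measures on finite orbits. For $x\notin W$, almost surely $\frac1n\sum_{t<n}\delta_{x_t}\to m$. Any sequence of distinct finite orbits equidistributes to $m$.

**(T2) Bénard–He [BH2, Theorem 1.2], valid for any lattice.** Given $\omega\in(0,1]$, there is $\varepsilon>0$ with the following property for small $\delta$. If a probability $\nu$ satisfies $\nu(B(y,r))\le r^\omega$ for all $y$ and all $r\in[\delta,\delta^\varepsilon]$, then
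$$\mathcal W(\nu P^n,m)\le\delta^\varepsilon+2\nu\{\mathrm{inj}\le\delta^\varepsilon\}\qquad(n\ge|\log\delta|).$$

**(T3) Margulis functions [EM, BQ1].** There are $\omega\in(0,1]$ and a function $V_0\ge1$, with $C^{-1}e^{c\,\mathrm{dist}(x,o)}\le V_0(x)\le Ce^{C\mathrm{dist}(x,o)}$, such that
$$\mathbb E V_0(xw_n)\le Ce^{-cn}V_0(x)+C,$$
$$\mathbb E\,\mathrm{dist}(xw_n,yw_n)^{-\omega}\le Ce^{-cn}\big(\mathrm{dist}(x,y)^{-\omega}+V_0(x)\big)+C.$$
In rank one, the first inequality holds for every sufficiently small power of $e^{\mathrm{dist}_M(x,o)}$.

**(T4) Non-concentration [BQ3, Lemma 14.11].** Let $F$ be a finitely generated free group, $S$ the set of its generators and their inverses, and $\iota:F\to G$ a homomorphism with Zariski-dense image. Fix a non-trivial irreducible complex algebraic representation $E$ on which $G$ is proximal. For example, take the one generated by the top exterior power of the Iwasawa subalgebra $\mathfrak n$. For large $t$, and all unit $v\in E$ and $f\in E^*$, the proportion of $w\in S^t$ with $|f(\iota(w)v)|\le e^{-Ct}$ is less than $e^{-ct}$.

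**(T5) Furstenberg–Zimmer [Z, §§3.1–3.2; BDL].** Let $H$ be the group of points of a connected adjoint absolutely simple group over a local field of characteristic zero, acting algebraically on a variety. Its orbits on points and on probability measures are locally closed. A probability invariant under an unbounded Zariski-dense subgroup is carried by the $H$-fixed points.

**(T6) Effective algebraic geometry [Br; BPR, Ch. 13].** Let $\mathcal Z\subset\mathbb C^q$, with $q$ fixed, be defined by integer polynomials of degree at most $b$ and coefficients at most $e^b$, where $b\ge2$. Suppose they all have modulus at most $e^{-L}$ at a point $\theta$ of a fixed bounded set, with $L\ge b^C$. Then $\mathrm{dist}(\theta,\mathcal Z)\le e^{-L/b^C}$. Also, each connected component of $\mathcal Z$ contains an algebraic point of degree and height at most $b^C$.

**Heights.** By Vinberg's theorem, $G=\mathbf G(\mathbb K)^\circ$ for an adjoint $k$-group $\mathbf G\subset SL_D$ with $\Lambda\subset\mathbf G(k)$, where $D=\dim_{\mathbb K}\mathfrak g$. Heights are absolute and logarithmic. For a matrix of determinant one we use $h(A)=\sum_vn_v\log\|A\|_v$, with operator norms and the usual normalized weights. Every term of this sum is non-negative. We use Northcott's theorem and Liouville's inequality. We also use that the value of a fixed rational function has height $O(1+\text{heights of its arguments})$.

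**Lemma 1.** In the setting of (T4), there are $c,C$ with the following property for large $t$. Let $\mathcal A\subset S^t$ have proportion at least $e^{-ct}$, and let $w_0\in\mathcal A$ and $p\in G$. If elements $\lambda_w\in G$ satisfy
$$\mathrm{dist}\big(p^{-1}\lambda_wp,\ \iota(ww_0^{-1})\big)\le e^{-Ct}\qquad(w\in\mathcal A),$$
then they act irreducibly on $E$.

*Proof.* Otherwise there are unit $f,v$ with $f(p^{-1}\lambda_wpv)=0$ for all $w\in\mathcal A$. For large $C$ this contradicts (T4), applied to $f$ and the normalization of $\iota(w_0)^{-1}v$. ∎

## 3. Sparse approximations of Haar measure

A *sparse sequence* consists of probabilities $\nu_j\to m$ and numbers $N_j,L_j$ such that
$$|\mathrm{supp}\,\nu_j|\le N_j,\qquad N_j\to\infty,\qquad L_j/\log N_j\to\infty.$$
Call $g\in G$ an *almost symmetry* if, for some $C$, the measures $\nu_jg$ and $\nu_j$ can be coupled within distance $Ce^{-L_j}$ with probability tending to 1. By gluing couplings, the almost symmetries form a group $\Gamma_\infty$.

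**In this section we are given a sparse sequence with $\Gamma_\infty$ Zariski dense.** We often omit $j$. "Most" means all but a proportion tending to zero.

Choose $\iota:F\to\Gamma_\infty$ as in (T4), and a Dirichlet domain $\mathcal D\subset G$ for $\Lambda$. After rounding weights, $\nu_j$ is the empirical measure of a family $(\Lambda p_i)_{i\in I}$, with $p_i\in\mathcal D$ and $|I|=N^2$. By the Birkhoff–von Neumann theorem, the couplings for the generators can be replaced by permutations.

Thus $F$ acts on $I$ on the right, and most edges $(i,s)\in I\times S$ admit $\alpha(i,s)\in\Lambda$ with
$$\mathrm{dist}\big(p_i\iota(s),\ \alpha(i,s)p_{is}\big)\le Ce^{-L}.$$
Call such an edge *good* if moreover $p_i,p_{is}\in\Omega_j$. Here the compact sets $\Omega_j$ exhaust $G$ as slowly as we wish. We make these choices for the generators, and give a reversed edge the same status and the inverse label.

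If the path from $i$ spelled by a word $w$ is good, let $\alpha(i,w)$ be the product of its labels. Then
$$\mathrm{dist}\big(p_i\iota(w),\ \alpha(i,w)p_{iw}\big)\le e^{-L+C|w|}.\tag{2}$$

### Superrigidity

Passing from equidistribution to superrigidity is the scheme of [MM, BFMS]. The minimal-stabilizer argument in (b) comes from Margulis and Bader–Furman.

**Lemma 2.** Let $H$ be as in (T5). Let homomorphisms $\tau_j:\Lambda\to H$ and $\rho_j:F\to H$ converge to homomorphisms $\tau,\rho$ with Zariski-dense images. Suppose there are $b_i\in H$ with
$$b_i\rho_j(s)=\tau_j(\alpha(i,s))\,b_{is}\quad\text{for most edges.}\tag{3}$$

(a) If $\rho(F)$ is unbounded, there is a continuous homomorphism $\pi:G\to H$ such that $\rho=\pi\circ\iota$ and $\tau$ is conjugate to $\pi|_\Lambda$.

(b) If the local field is non-archimedean, then $\rho(F)$ and $\tau(\Lambda)$ are bounded.

*Proof.* Take a limit of the empirical measures of $(p_i,[b_i])$ on $\overline{\mathcal D}\times\mathbb P(\mathrm{End}\,\mathfrak h)$. Its first marginal is Haar measure. The element of $\Lambda$ returning $p\iota(s)$ to $\mathcal D$ is locally constant off a null set, so (3) passes to the limit. Disintegrating and extending equivariantly gives a measurable map $\Phi:G\to\mathrm{Prob}(\mathbb P(\mathrm{End}\,\mathfrak h))$ with
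$$\Phi(\lambda x\iota(w))=\tau(\lambda)\Phi(x)\rho(w)\quad\text{a.e.}$$
Each $\Phi(x)$ is carried by the closure of $H$.

Choose $g=\iota(w)$ that generates an unbounded group and lies on a one-parameter subgroup $(g^t)$. A suitable power of a loxodromic element will do. By Howe–Moore, $g$ is mixing on $X$. A closed subgroup containing $\iota(F)$ and $(g^t)$ equals $G$, because its Lie algebra is a non-zero ideal.

(a) The law of $\ker b$, for $b\sim\Phi(x)$ and $x\sim m$, is $\rho(F)$-invariant. By (T5), $\ker b=0$ almost surely, so $b\in H$. For independent $b,b'\sim\Phi(x)$, the averaged law of $b^{-1}b'$ is invariant under conjugation by $\rho(F)$. By (T5) it is $\delta_1$. Hence $\Phi(x)=\delta_{b(x)}$.

For $a\in G$, the function $f_a(x)=b(x)^{-1}b(xa)$ is defined on $X$. If $a=g^t$, then $f_a(xg)=\rho(w)^{-1}f_a(x)\rho(w)$. By Poincaré recurrence, $f_a$ takes values in a subspace of $\mathrm{End}\,\mathfrak h$ on which this conjugation preserves a norm. For that norm, $\|f_a(x)-f_a(y)\|$ is $g\times g$-invariant. It is therefore constant, and the constant is zero by separability.

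The elements $a$ for which $f_a$ is a constant $\pi(a)$ form a closed subgroup, on which $\pi$ is a continuous homomorphism. This subgroup contains $\iota(F)$ and $(g^t)$, so it is $G$. By Fubini, $b(x)=b_0\pi(x)$ for some $b_0$, which proves (a).

(b) A continuous homomorphism $G\to H$ is now trivial, so $\rho(F)$ is bounded by (a). Average $\Phi$ on the right over the closure of $\rho(F)$. This gives $\Psi$ with $\Psi(\lambda x\iota(w))=\tau(\lambda)\Psi(x)$ for all $w\in F$.

By (T5) and ergodicity, $\Psi$ takes values in one orbit $H/J$. Left multiplication by $H$ has no fixed point in $\mathbb P(\mathrm{End}\,\mathfrak h)$, so $J$ is compact or not Zariski dense. Enlarge $J$ to a compact open subgroup or to a proper algebraic subgroup. We claim that $\Psi(xg^t)=\Psi(x)$.

If $J$ is open, the set where this equality holds is $g$-invariant and has positive measure for small $t$. The claim follows by ergodicity.

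If $J$ is algebraic, put $\Psi_T(x)=(\Psi(xg^t))_{t\in T}$ for finite sets $T\ni0$. Again $\Psi_T$ takes values in one orbit $H/J_T$. Choose $T$ so that the Zariski closure of $J_T$ has least dimension, and then fewest components. Considering $T\cup(T+t)$ shows that $\Psi_T(x)$ and $\Psi_T(xg^t)$ have the same stabilizer. So
$$\Psi_T(xg^t)=\Psi_T(x)n_t(x),\qquad n_t(x)\in N_H(J_T)/J_T.$$
By ergodicity of $g$, each $n_t$ is constant. Then $t\mapsto n_t$ is a measurable homomorphism from $\mathbb R$ to a totally disconnected locally compact group, hence trivial. This proves the claim.

It follows that $\Psi$ is $G$-invariant, so $\tau(\Lambda)$ lies in a conjugate of $J$. By Zariski density we are in the compact case. ∎

### Lattices with algebraic traces

**Proposition 3.** Suppose $k$ is a number field. Then $\Lambda$ is arithmetic and $\Gamma_\infty$ is discrete. Moreover, a $G$-conjugate of $\iota(F)$ lies in $\mathbf G(k)$ and is virtually contained in $\Lambda$.

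*Proof.* **Step 1: closing up.** In this step "close" means within $e^{-L+o(L)}$, and "small height" means height $o(L)$. By Liouville, close numbers of small height in a fixed number field are equal.

Let $t=\lceil\sqrt{L\log N}\rceil$, so that $\log N=o(t)$ and $t=o(L)$. Let $\Omega_j$ grow so slowly that, on good edges, $h(\alpha(i,s))=o(L/t)$ and $\log\|p_i\|=o(L)$.

Let $Q$ be the operator of the simple random walk on $I^2$ for the diagonal action, killed when either coordinate uses a bad edge. It is self-adjoint on normalized $\ell^2(I^2)$, and $\varepsilon=\langle1,(1-Q)1\rangle\to0$. Let $f$ be the spectral projection of the constant function $1$ to $[1-\sqrt\varepsilon,1]$. Then $\|1-f\|_2^2\le\sqrt\varepsilon$. Also $f=Q^tf'$, where
$$\|f'\|_\infty\le|I|(1-\sqrt\varepsilon)^{-t}=e^{o(t)}.$$
Hence $Q^t1\ge e^{-o(t)}$ at most pairs $(i,i')$.

Fix such a pair. By pigeonhole, there is a set $\mathcal A\subset S^t$ of proportion $e^{-o(t)}$ spelling good paths from $(i,i')$ to a single endpoint. Fix $w_0\in\mathcal A$, and put
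$$\lambda_w=\alpha(i,w)\alpha(i,w_0)^{-1},\qquad\lambda'_w=\alpha(i',w)\alpha(i',w_0)^{-1}.$$
These have small height. By (2) and Lemma 1, both families are irreducible on $E$, which is defined over a fixed number field.

By (2), $p_ip_{i'}^{-1}$ solves the linear system $\lambda_wZ=Z\lambda'_w$ in $\mathrm{End}\,E$ up to an error $e^{-L+o(L)}$. Non-zero minors of this system have modulus at least $e^{-o(L)}$. By Cramer's rule, $p_ip_{i'}^{-1}$ is close to an exact non-zero solution. By Schur's lemma, the solutions form a line spanned by an invertible matrix of small height.

By Liouville, this line satisfies the homogeneous equations of $\mathbf G\subset PGL(E)$. So it is an element $b(i,i')\in\mathbf G(\overline{\mathbb Q})$ of small height, close to $p_ip_{i'}^{-1}$. It is the only element conjugating every $\lambda'_w$ to $\lambda_w$. It is therefore Galois invariant, and lies in $\mathbf G(k)\cap G$.

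Choose $i_0$, with $p_{i_0}$ in a fixed compact set, such that $b_i=b(i,i_0)$ exists for most $i$. Set $b_i=1$ otherwise. For most edges, $b_i^{-1}\alpha(i,s)b_{is}$ has small height and is close to $p_{i_0}\iota(s)p_{i_0}^{-1}$. By Liouville its value $\rho_j(s)$ does not depend on $i$.

We obtain $\rho_j:F\to\mathbf G(k)$ satisfying (3), with $\tau_j$ the inclusion. Along a subsequence, $\rho_j$ converges to a $G$-conjugate $\rho_\infty$ of $\iota$.

**Step 2: a good basis.** The group $F'=[F,F]$ has Zariski-dense image under $\rho_\infty$. Let $\hat h_j(w)$ be the weighted sum, over all places, of the logarithm of the spectral radius of $\rho_j(w)$. Up to a constant, it bounds the heights of the eigenvalues and of the trace.

Choose $w_0\in F'$ such that $\rho_\infty(w_0)$ has a simple eigenvalue. For large $j$, so does $\rho_j(w_0)$. The corresponding spectral projector $e\otimes f$ is a polynomial in $\rho_j(w_0)$, with coefficients of height $O(1+\hat h_j(w_0))$.

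By irreducibility, there are fixed $u_a,u'_a\in F'$, $1\le a\le D$, such that $(\rho_j(u_a)e)$ and $(f\rho_j(u'_a))$ are bases for large $j$. In the first basis, the matrix of $\rho_j(w)$ is $\mathsf M(1)^{-1}\mathsf M(w)$, where
$$\mathsf M(w)_{a'a}=\mathrm{tr}\big((e\otimes f)\rho_j(u'_{a'}wu_a)\big).$$

Furthermore, $\rho_j(s)$ is, up to a scalar, the only solution of $Z\rho_j(u)=\rho_j(sus^{-1})Z$, where $u$ ranges over a suitable fixed finite subset of $F'$. Since $F'$ is normal, only traces of elements of $F'$ are involved. So, in this basis,
$$h_j:=\sum_{s\in S}h(\rho_j(s))\le C\Big(1+\max_{w\in\mathcal F}\hat h_j(w)\Big)\tag{4}$$
for a fixed finite set $\mathcal F\subset F'$.

The basis is defined over an extension of $k$ of degree at most $D$. In Step 3 we use it, multiplying the $b_i$ on the right by the change of basis. This preserves (3).

**Step 3: $h_j$ is bounded.** We sum local estimates over all places, in the spirit of Breuillard's height gap theorem. Put $\ell_v=\sum_s\log\|\rho_j(s)\|_v$ and
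$$\theta_v(w)=\frac1{|I|}\sum_i\log\frac{\|b_i\rho_j(w)\|_v}{\|b_i\|_v}.$$

Fix $\varepsilon>0$. By tightness there is a finite set $\Lambda_\varepsilon\subset\Lambda$ such that, for large $j$ and each $s$, relation (3) holds with $\alpha(i,s)\in\Lambda_\varepsilon$ for a proportion at least $1-\varepsilon$ of the $i$. Put $a_v=\max_{\alpha\in\Lambda_\varepsilon}\log(\|\alpha\|_v\|\alpha^{-1}\|_v)$, so that $\sum n_va_v\le C_\varepsilon$. Since $i\mapsto is$ is a permutation,
$$|\theta_v(sw)-\theta_v(s)-\theta_v(w)|\le2\varepsilon|w|\ell_v+a_v.$$
Consequently
$$|\theta_v(uw)-\theta_v(u)|\le C_{u,w}(\varepsilon\ell_v+a_v)\qquad(u\in F,\ w\in F').\tag{5}$$

By Zariski density and Burnside's theorem, choose $U\subset F$ with $|U|=2D^3$ such that any $D^2$ of the matrices $\rho_\infty(u)$ form a basis of the matrix algebra. The same then holds for $\rho_j$, for large $j$.

Express the matrix units in each of these bases. The coefficients have height $O(1+h_j)$. This gives numbers $\Delta_v\ge\max_{u\in U}\|\rho_j(u)^{\pm1}\|_v$, with $\sum n_v\log\Delta_v\le C(1+h_j)$, having the following property. For any invertible $b,A$, fewer than $D^2$ elements $u\in U$ violate
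$$\|b\rho_j(u)A\|_v\ge\|b\|_v\|A\|_v/\Delta_v.$$
If $\det A=1$, even those elements satisfy $\|b\rho_j(u)A\|_v\ge\|b\|_v\|A\|_v^{1-D}/\Delta_v$. Averaging over $u$ and $i$ gives
$$\frac1{|U|}\sum_{u\in U}\theta_v(uw)\ge\tfrac12\log\|\rho_j(w)\|_v-\log\Delta_v.$$

Combine this with (5) and $\theta_v(u)\le\log\Delta_v$, and sum over $v$. For $w\in F'$ and large $j$,
$$h(\rho_j(w))\le C(1+h_j)+C_w(\varepsilon h_j+C_\varepsilon),$$
where **$C$ does not depend on $w$ or $\varepsilon$**.

Suppose $h_j\to\infty$ along a subsequence. Then $\limsup h(\rho_j(w))/h_j\le C$ for all $w\in F'$. Since $n\hat h_j(w)\le h(\rho_j(w^n))$ for every $n$, we get $\hat h_j(w)=o(h_j)$. This contradicts (4).

**Step 4: arithmeticity.** By Northcott, the $\rho_j$ have finitely many characters. So for large $j$ they have the character of $\rho_\infty$.

Return to the original basis. By absolute irreducibility, $\rho_j=T_j\rho_\infty T_j^{-1}$ with $T_j\to1$ in $PGL_D(\mathbb K)$. The $T_j$ normalize $\mathbf G$, so they lie in $G$ for large $j$. Thus the $\rho_j$ are $G$-conjugate to $\iota$. By uniqueness of conjugating elements, they are $\mathbf G(k)$-conjugate to each other. After modifying the $b_i$, we may assume that $\rho_j=\rho$ is constant.

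By Lemma 2(b), $\Lambda$ and $\rho(F)$ are bounded at every finite place.

Let $\psi:k\to\mathbb C$ be an embedding with $\psi\rho(F)$ unbounded. Lemma 2(a) gives a non-trivial continuous $\pi:G\to\mathbf G^\psi(\mathbb C)$. If $\mathbb K=\mathbb R$, its complexified derivative is an isomorphism. If $\mathbb K=\mathbb C$, its derivative is a linear or antilinear isomorphism. Comparing traces on $\Lambda$ shows that $\psi$ is the inclusion or its complex conjugate.

In particular this applies to any $\psi$ fixing $k'=\mathbb Q(\mathrm{tr}\,\rho(F))$ pointwise. If $\mathbb K=\mathbb C$, then $k'\not\subset\mathbb R$ by Zariski density in the real group $G$. So such a $\psi$ is the inclusion, and $k'=k$.

At every other archimedean place $v$, the group $\rho(F)$ is bounded, so its adjoint traces are real. Since $k'=k$, the place $v$ is real. Then $\mathbf G(k_v)$ is compact, because it contains a bounded Zariski-dense subgroup.

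By Borel–Harish-Chandra, $\mathbf G(\mathcal O_k)$ is a lattice in $\mathbf G(\mathbb K)$. It virtually contains the finitely generated groups $\Lambda$ and $\rho(F)$. Hence $\Lambda$ is arithmetic and virtually contains $\rho(F)$.

Finally, any element of $\Gamma_\infty$ can be included among the generators. So all traces of $\Gamma_\infty$ are integers of $k$ of modulus at most $D$ at the other archimedean places. They form a closed discrete subset of $\mathbb K$. As $\Gamma_\infty$ spans the matrix algebra, it is discrete. ∎

### Fuchsian lattices

**Proposition 4.** Let $G=PSL_2(\mathbb R)$ and $\lambda\in\Lambda$. There is $C$ such that the following holds with $d_j=(\log N_j)^C$. For all large $j$ with $L_j\ge d_j$, the number $\mathrm{tr}\,\lambda$ is within $e^{-L_j/d_j}$ of an algebraic number of degree and height at most $d_j$.

*Proof.* Let $\Omega_j$ grow so slowly that good labels have word length at most $\log N$ in $\Lambda$.

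We partition $I$ by the standard ball-growing procedure. Grow a ball in the remaining good graph until one more step would multiply its size by less than $1+1/\log N$. Remove that ball and repeat. The pieces have diameter $O(\log^2N)$, and most edges are good and stay inside a piece.

Choose a piece at random, with probability proportional to its size. Its empirical measure is asymptotically $\iota(F)$-invariant, and has mean $\nu_j\to m$. Since $m$ is ergodic, this empirical measure tends to $m$ in probability. So we may replace $I$ by one suitable piece, completing the permutations with bad edges.

Choose $i_0\in I$ with $p_{i_0}$ in a fixed compact set. Choose good paths $u_i$ from $i_0$ to $i$, of length $O(\log^2N)$. In the affine $\mathbb Q$-variety $\mathrm{Hom}(\Lambda,PGL_2\mathbb C)\times\mathrm{Hom}(F,PGL_2\mathbb C)$, define $\mathcal Z_j$ by the equations
$$\rho(w)=\tau(\alpha(i_0,w)),\qquad w=u_i\,s\,u_{is}^{-1},\quad (i,s)\text{ good}.$$
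Every point of $\mathcal Z_j$ satisfies (3), with $b_i=\tau(\alpha(i_0,u_i))^{-1}\rho(u_i)$.

The equations have degree and logarithmic coefficient size $O(\log^3N)$. By (2), they hold up to $e^{-L+O(\log^2N)}$ at $\theta_j=(\mathrm{id},p_{i_0}\iota p_{i_0}^{-1})$. By (T6), some connected component $\mathcal Z'_j$ of $\mathcal Z_j$ passes within $\exp(-L/(\log N)^C)$ of $\theta_j$. By the second part of (T6), it now suffices to show that $\mathrm{tr}\,\tau(\lambda)$ is constant on $\mathcal Z'_j$ for large $j$.

Suppose this fails along a subsequence. Then $\mathrm{tr}\,\tau(\lambda)$ is unbounded on $\mathcal Z'_j$. Let $\chi$ be the map to the product of the two character varieties, embedded in affine space. The set $\chi(\mathcal Z_j')$ is connected and unbounded, and its distance to $\chi(\mathrm{id},\iota)$ tends to zero. So, for any fixed $\eta>0$ and large $j$, there is $(\tau_j,\rho_j)\in\mathcal Z_j'$ whose image is at distance exactly $\eta$ from $\chi(\mathrm{id},\iota)$.

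Near a pair of Zariski-dense representations, $\chi$ is open and its fibres are conjugacy classes. For small $\eta$, we may therefore conjugate $\tau_j$ and $\rho_j$ separately so that a subsequence converges to a pair $(\tau,\rho)$ of non-elementary representations. Relation (3) persists after modifying the $b_i$.

Lemma 2(a) applies. Every non-trivial continuous homomorphism $PSL_2\mathbb R\to PGL_2\mathbb C$ is conjugate to the inclusion. So $\chi(\tau,\rho)=\chi(\mathrm{id},\iota)$, contradicting $\eta>0$. ∎

## 4. Proofs of Theorems B and C

Call $(\Lambda,\mu)$ an *arithmetic pair* if $\Lambda$ is arithmetic, $\mu$ is finitely supported, and a conjugate of $\Gamma$ lies in $\mathbf G(k)$ and is virtually contained in $\Lambda$. For such pairs, Theorem B is the theorem of Bénard and He, after a right translation. **In this section assume the pair is not arithmetic.**

If $k$ is a number field, then

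$(\ast)$ there is no sparse sequence for which $\mu$-almost every $g$ is an almost symmetry.

Indeed, for such a sequence $\Gamma_\infty$ would be Zariski dense, hence discrete by Proposition 3. So $\mathrm{supp}\,\mu$ would be a finite subset of $\Gamma_\infty$, and Proposition 3 would make the pair arithmetic.

Next, **$W$ is finite**. Otherwise, by (T1), uniform measures on distinct finite orbits form a sparse sequence with $\Gamma\subset\Gamma_\infty$ and with $L_j$ as large as we like. If $k$ is a number field, this contradicts $(\ast)$. If some $\mathrm{tr}\,\lambda$ is transcendental, choose $L_j\ge N_j$ so large that no algebraic number of degree and height at most $N_j$ is within $e^{-L_j/N_j}$ of it. This contradicts Proposition 4.

Every Zariski-dense subgroup contains a finitely generated Zariski-dense subgroup. Applying the above to a measure on its generators **proves Theorem C**.

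Put $V(x)=V_0(x)+\sum_{y\in W}\mathrm{dist}(x,y)^{-\omega}$. Since $\Gamma$ permutes $W$, (T3) gives $P^nV\le Ce^{-cn}V+C$. Let $e^{C_0}\geq 1$ be a Lipschitz constant for all maps $x\mapsto xg^{\pm1}$, $g\in\mathrm{supp}\,\mu$. Consider the property
$$\mathsf D(n,a):\qquad \mathbb P\big(\mathrm{dist}(xw_n,y)\le e^{-(C_0+1)n}\big)\le e^{-a}\quad\text{for all }y\text{ and all }x\text{ with }V(x)\le e^a.$$

**Lemma 5.** Suppose $\mathsf D(n_j,a_j)$ fails for every $j$, where $\sum_j(\sqrt{a_j/n_j}+e^{-a_j})<\infty$. Then there is a sparse sequence, with $L_j=n_j$ and $N_j=\lceil n_je^{2a_j}\rceil$, for which $\mu$-almost every $g$ is an almost symmetry.

*Proof.* Take $x,y$ violating $\mathsf D(n,a)$, and let $\mathbb P'$ be $\mathbb P$ conditioned on the event in question. Put $y_t=yg_n^{-1}\cdots g_{t+1}^{-1}$ and $\delta=e^{-n}$. Under $\mathbb P'$ we have $\mathrm{dist}(x_t,y_t)\le\delta$ for $0\le t\le n$. Let $\bar\nu$ be the $\mathbb P'$-law of $x_t$, for $t$ uniform in $\{0,\dots,n-1\}$.

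*Few points.* Let $Z_t=\{z:\mathbb P(\mathrm{dist}(x_t,z)\le\delta)\ge e^{-2a}\}$. The points $x_t$ and $y_t$ are independent under $\mathbb P$, so $\mathbb P'(y_t\notin Z_t)\le e^{-a}$. A maximal $3\delta$-separated subset of $Z_t$ has at most $e^{2a}$ points. Hence, outside probability $e^{-a}$, the measure $\bar\nu$ can be coupled within $4\delta$ to a measure $\nu_j$ on at most $N_j$ points.

*Almost invariance.* The relative entropy of the $\mathbb P'$-law of $(g_1,\dots,g_n)$ with respect to $\mu^{\otimes n}$ is at most $a$. Apply the chain rule forwards and backwards, and then Pinsker's inequality. With $t$ uniform, each of the pairs $(x_t,g_{t+1})$ and $(y_{t+1},g_{t+1})$ is within total variation $\sqrt{a/n}$ of the product of its first marginal with $\mu$.

Now condition on $g_{t+1}=g$. We have $\mathrm{dist}(x_tg,y_{t+1})\le\delta$. Also, the unconditional law of $y_{t+1}$ couples to $\bar\nu$ within $\delta$, outside probability $1/n$. We obtain a coupling of $\nu_jg$ and $\nu_j$ within $C\delta$, whose failure probability has $\mu$-mean $O(\sqrt{a/n}+e^{-a})$. By summability, it tends to zero for $\mu$-almost every $g$.

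*Convergence to $m$.* For suitable $n_0$ and $\beta<1$, the function $\tilde V=\sum_{t<n_0}\beta^{-t}P^tV$ is comparable to $V$ and satisfies $P\tilde V\le\beta\tilde V+b$. For large $T$ put
$$\phi=\log\frac{\tilde V+T}{\beta\tilde V+b+T}.$$
Then $\phi\ge-b/T$ everywhere, and $\phi\ge c$ on $\{\tilde V\ge T\}$, with $c$ independent of $T$.

The Donsker–Varadhan process $(\tilde V(x_n)+T)\exp\sum_{t<n}\phi(x_t)$ is a $\mathbb P$-supermartingale. Jensen's inequality under $\mathbb P'$ gives $n\bar\nu(\phi)\le a+\log(\tilde V(x)+T)=o(n)$. Thus $\limsup\bar\nu\{\tilde V\ge T\}\le C/T$.

So every limit of $\nu_j$ is a probability giving no mass to $W$. It is stationary by almost invariance, and equals $m$ by (T1). ∎

**Corollary 6.** If $k$ is a number field, there is $\gamma\in(0,1]$ such that $\mathsf D(n,\gamma n)$ holds for all large $n$. Otherwise, for every $B>0$, $\mathsf D(n,B\log n)$ holds for infinitely many $n$.

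*Proof.* If the first assertion fails, choose $n_j\ge j^5$ for which $\mathsf D(n_j,n_j/j^4)$ fails. Lemma 5 then contradicts $(\ast)$.

If the second fails, apply Lemma 5 with $n_j=2^j$, and then Proposition 4 to a transcendental trace. We get algebraic numbers $\xi_j$, of degree and height at most $j^C$, within $\exp(-2^j/j^C)$ of that trace. As in Gelfond's criterion, Liouville's inequality forces $\xi_j=\xi_{j+1}$ for large $j$. So the trace is algebraic, a contradiction. ∎

**Lemma 7.** There are $c,C$ such that, if $\mathsf D(n,a)$ holds with $C\le a\le n$, then
$$\mathcal W(\delta_xP^t,m)\le e^{-ca}\qquad\text{for all }x\text{ and }t\ge C(n+\log V(x)).$$

*Proof.* This reduction follows [BH1]. For $t_0\ge C\log V(x)$ we have $P^{t_0}V(x)\le C$. So $\nu=\delta_xP^{t_0+n}$ satisfies $\nu(V_0)\le C$, and gives mass at most $Ce^{-a}$ to balls of radius $e^{-(C_0+1)n}$. For $t_1=\lceil Cn\rceil$, Cauchy–Schwarz and (T3) give
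$$\nu P^{t_1}(B(y,r))^2\le\iint\mathbb P\big(\mathrm{dist}(zw_{t_1},z'w_{t_1})\le2r\big)\,d\nu(z)\,d\nu(z')\le Ce^{-a}+Cr^\omega.$$
Apply (T2) to $\nu P^{t_1}$, with exponent $\omega/3$ and $\delta=e^{-a}$. The injectivity-radius term is $O(e^{-ca})$, because $\nu P^{t_1}(V_0)\le C$. ∎

If $k$ is a number field, take $a=\gamma n$ and $n=\lceil C\log R\rceil$ in Lemma 7. Since $W_{R^A}=W$ for large $A$, this **proves Theorem B**.

## 5. Cusp excursions along finite orbits

From now on we are in the setting of Theorem A. We may assume $M$ has cusps, since the compact case is in [B].

Normalize the maximal sectional curvature to $-1$. In the real case put $\mathrm{ht}(x)=e^{\mathrm{dist}_M(x,o)}$ and $\kappa=\dim M-1$. In the complex case put $\mathrm{ht}(x)=e^{2\mathrm{dist}_M(x,o)}$ and $\kappa=\dim_{\mathbb C}M\geq 2$. Thus $\kappa=1$ for surfaces and $\kappa\ge2$ otherwise. The function $\log\mathrm{ht}$ is Lipschitz.

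Choose $\mathrm{ind}$ smooth above a compact core and constant along the rays going up the cusps. Its local Lipschitz constant is $O(\mathrm{ht})$. As in [B, Lemmas 3.2–3.3], and by (T3) with $\omega$ small,
$$m\{\mathrm{ht}>T\}\le CT^{-\kappa},\qquad\|\sigma(x,g)\|\le C\,\mathrm{ht}(x)\quad(g\text{ in a compact set}),\tag{6}$$
$$\mathbb E\,\mathrm{ht}(xw_n)^\omega\le Ce^{-cn}\mathrm{ht}(x)^\omega+C.\tag{7}$$

**Lemma 8.** Let $k$ be a number field and $N\ge3$.

(a) $W_N$ is $N^{-C}$-separated and lies within $C\log N$ of $o$. In particular $|W_N|\le N^{O(1)}$.

(b) For $y\in W_N$, $\ell\ge C(\log N)^C$ and $n,T\ge1$,
$$\sum_{\ell\le t\le n}\mathbb P(\mathrm{ht}(yw_t)>T)\le CnT^{-\kappa}.$$

*Proof.* Both parts are trivial if $W$ is finite. Otherwise the pair is arithmetic. After a right translation, $\Gamma$ lies in $\mathbf G(k)$ and is virtually contained in $\Lambda$. As $\Lambda$ contains non-trivial unipotents, no $\mathbf G(k_v)$ is compact. So $k$ is $\mathbb Q$ or imaginary quadratic.

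(a) Compare [BH1]. Integrating (T3) over the orbit of $y$ gives $V_0(y)\le CN$. So $y=\Lambda p$ with $\|p\|\le N^C$.

Let $\iota$ enumerate $\mathrm{supp}\,\mu$. A proportion at least $1/N$ of the words of length $\lceil C\log N\rceil$ send $y$ to one point. For these words, the elements $\lambda_w=p\iota(ww_0^{-1})p^{-1}$ lie in $\Lambda$ and have height $O(\log N)$. By Lemma 1 and Schur's lemma, as in Step 1 above, $p\in\mathbf G(k)$ and $h(p)=O(\log N)$.

If $\Lambda p\ne\Lambda p'$ are in $W_N$, each $p^{-1}\lambda p'$ is a non-identity matrix over $k$ with denominator at most $N^C$. This gives the separation.

(b) Restrict scalars to $\mathbb Q$. Each of $\Lambda,\Gamma$ preserves a $\mathbb Z$-lattice in $\mathfrak g_k$. Let $\Lambda_1\supset\Lambda$ and $\Lambda_2\supset\Gamma$ be the stabilizers of these lattices in $G$. Replacing $\Lambda$ by $\Lambda_1$ changes $\mathrm{ht}$ by a bounded factor. By the proof of (a), $y$ is then fixed by the principal congruence subgroup of $\Lambda_2$ of some level $3\le q\le N^C$.

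Strong approximation [N] says that the congruence closure of $\Gamma$ contains the image of an open subgroup of the $\hat{\mathbb Z}$-points of the simply connected cover. In particular it has finite index in the closure of $\Lambda_2$. So $|y\Lambda_2|\le C|y\Gamma|$.

The average of the uniform measures on $y\Lambda_2g$, over $g\in\Lambda_2\backslash G$, is $G$-invariant and hence is Haar measure. Restrict $g$ to a fixed bounded set of positive measure and use (6). We find that the proportion of $y\Lambda_2$, and hence of $y\Gamma$, in $\{\mathrm{ht}>T\}$ is at most $CT^{-\kappa}$.

Next, we show that $\Gamma$ modulo $q$ has diameter $O((\log q)^C)$, by the Solovay–Kitaev argument. Let $\mathfrak l$ be the ring of integer matrices in the Lie algebra of our $\mathbb Q$-group. Put $r=r_0\,\mathrm{rad}(q)$, with $r_0$ fixed and sufficiently divisible. For $a\ge2$ we have two facts.

- Modulo $r^{2a-1}$, the elements of $\Gamma$ congruent to $1$ modulo $r^a$ are exactly the $1+r^aY$ with $Y\in\mathfrak l$. This follows from strong approximation and the $p$-adic exponential and logarithm.
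- Every element of $r\mathfrak l$ is a sum of boundedly many brackets in $\mathfrak l$, because the Lie algebra is perfect.

Modulo $r^{3a-1}$, the commutator of lifts of $1+r^aY$ and $1+r^aY'$ is $1+r^{2a}[Y,Y']$. So the diameter $\Delta(b)$ of $\Gamma$ modulo $r^b$ satisfies $\Delta(3a-1)\le C\Delta(2a+1)$. Hence $\Delta(b)\le b^C\Delta(9)$.

Salehi Golsefidy [SG] proved that the reductions of a finitely generated integral linear group with perfect connected Zariski closure, modulo fixed powers of square-free integers, are expanders. Thus $\Delta(9)\le C\log r$. Since $q$ divides $r^{\lceil\log_2q\rceil}$, the diameter bound follows.

By the Poincaré inequality, the operator $P'=(1+P)/2$ has norm at most $1-c(\log q)^{-C}$ on mean-zero functions on $y\Gamma$. So all entries of $P'^{\,\ell}$ are at most $2/|y\Gamma|$. The binomial expansion gives, entrywise,
$$\sum_{t=\ell}^nP^t\le\sum_{t=0}^nP^tP'^{\,\ell}\le\frac{2(n+1)}{|y\Gamma|}.$$
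Summing over the points with $\mathrm{ht}>T$ proves (b). ∎

## 6. Proof of Theorem A(1)

**Proposition 9.** Let $k$ be a number field and $0<p<\kappa$. For every $x\in X$, almost surely
$$\limsup_n\frac1n\sum_{t<n}\mathrm{ht}(x_t)^p<\infty.$$

*Proof.* Put $f=\mathrm{ht}^p$ and $\beta=\kappa/p>1$. Fix a large $n$. Let $N=n^{\beta A}$ and $\ell=\lceil(\log n)^C\rceil$, with $C$ large. Choose $\eta=N^{-O(1)}$ so that $(1+e^{C_0})\eta$ is less than both $1$ and the separation of $W_N$.

Start the walk at any $z$ with $f(z)\le n$. If $\mathrm{dist}(z,W_N)\ge\eta$, put $\tau=0$. Otherwise let $y\in W_N$ be the nearest point, and let $\tau\le\infty$ be the first time at which $\mathrm{dist}(zw_t,yw_t)\ge\eta$.

Before time $\tau$, we have $f(z_t)\le Cf(yw_t)$, so Lemma 8(b) applies. At time $\tau$, the walk is at distance at least $\eta$ from $W_N$ and $O(\log n)$ from $o$. By Theorem B and the strong Markov property, its law $\ell$ or more steps later is within $n^{-\beta}$ of $m$. Test against Lipschitz cutoffs of $\log f$. With $J=[0,\ell)\cup[\tau,\tau+\ell)$, we get
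$$\mathbb E\,\#\{t<n':t\notin J,\ f(z_t)>T\}\le Cn'T^{-\beta}\qquad(n'\ge1,\ 1\le T\le n).\tag{8}$$

Now start at $x$, and fix $1/\beta<a<b<1$. Each of the following statements fails with probability $O(n^{-c})$.

1. For all $t<\ell$, and all $t<n$ outside $J$, we have $f(x_t)\le n^a$. This follows from (7) and (8).
2. For all $t<n$ in $J$, we have $f(x_t)\le n^b$. Indeed, statement 1 gives $f(x_\tau)\le Cn^a$ when $\tau<n$, and we apply (7) from time $\tau$. So the times in $J$ contribute at most $2\ell n^b=o(n)$ to the sum.
3. The times $t<n$ outside $J$ with $n^{1/10}<f(x_t)\le n$ contribute at most $n$. By (8), their expected contribution is $O(n^{1-(\beta-1)/10})$.
4. We have $\sum_{t<n}\min(f(x_t),n^{1/10})\le Cn$.

To prove statement 4, cut time into blocks of length $q=\lceil\sqrt n\rceil$. Discard the blocks that start where $f>n$. On the events in statements 1 and 2 there are none. Apply (8) afresh at the start of each remaining block. The conditional mean of the block sum is at most $Cq+2\ell n^{1/10}=O(q)$. The conditionally centred block sums are martingale differences with total variance $O(n^{17/10})$. Chebyshev's inequality gives statement 4.

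Hence $\sum_{t<n}f(x_t)\le Cn$ outside probability $O(n^{-c})$. Borel–Cantelli along $n=2^j$ finishes the proof. ∎

Let $M$ not be a surface, and let $x\notin W$. Then $k$ is a number field and $\kappa\ge2$, so Proposition 9 applies with $p=3/2$.

The function $\varphi(z)=\int\sigma(z,g)\,d\mu(g)$ is continuous and $O(\mathrm{ht})$. Proposition 9 makes it uniformly integrable for the empirical measures of almost every trajectory. So (T1) gives $\frac1n\sum_{t<n}\varphi(x_t)\to m(\varphi)$. As in [B], $m(\varphi)=0$, because $g\mapsto\int\sigma(z,g)\,dm(z)$ is a homomorphism from a perfect group to $\mathbb R^d$.

The martingale $\sigma(x,w_n)-\sum_{t<n}\varphi(x_t)$ has increments $O(\mathrm{ht}(x_t))$. By Proposition 9 and summation by parts, $\sum_{t\geq1}(\mathrm{ht}(x_t)/t)^{3/2}<\infty$ almost surely. Chow's strong law [HH, Theorem 2.18] shows that the martingale is $o(n)$. This proves Theorem A(1). ∎

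## 7. Proof of Theorem A(2)

Now $M$ is a surface and $\kappa=1$.

Modulo $E_C$, the map $\mathrm{ind}$ is bounded on each component of the preimage of a cusp. So $\sigma$ modulo $E_C$ is continuous, and bounded for $g$ in compact sets. The last argument of Section 6 applies to it without Proposition 9. Hence, for $x\notin W$, almost surely all accumulation points lie in $E_C$. It remains to prove the reverse inclusion.

**Lemma 10.** Given $B,\varepsilon>0$, there are an infinite set $\mathcal N\subset\mathbb N$ and sets $X_n\subset X$, for $n\in\mathcal N$, with the following properties.

- $m(X_n)\to1$, and every $x\notin W$ lies in infinitely many $X_n$.
- For $x\in X_n$ and $t\ge n^\varepsilon$, we have $\mathcal W(\delta_xP^t,m)\le n^{-B}$ and $\mathbb P(x_t\notin X_n)\le n^{-2}$.

*Proof.* Suppose first that $k$ is a number field. For all large $n$, put $N=n^{AB}$ and
$$X_n=\{V_0\le n^3,\ \mathrm{dist}(\cdot,W_N)\ge n^{-B'}\},$$
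with $B'$ large. Theorem B gives the equidistribution bound. Summing (T3) over $y\in W_N$ gives
$$\mathbb P(x_t\notin X_n)\le Cn^{-3}+C|W_N|n^{-\omega B'}\le n^{-2}.$$
Lemma 8(a) also gives $m(X_n)\to1$. If $x\notin X_n$ for all large $n$, there are $y_n\in W_{n^{AB}}$ within $n^{-B'}$ of $x$. Separation forces $y_n=y_{n+1}$ eventually, so $x\in W$.

If $k$ is not a number field, then $W$ is finite. Take $X_n=\{V\le n^3\}$ and $n=\lceil t_0^{2/\varepsilon}\rceil$, where $t_0$ ranges over the large integers satisfying $\mathsf D(t_0,B'\log t_0)$. For large $B'$, Corollary 6, Lemma 7 and the inequality for $P^tV$ give the assertions. ∎

By [B, Proposition 3.7], when $x$ has law $m$, the variable $\sigma(x,w_n)/n$ converges in law to a Cauchy law $\varpi$ with support $E_C$.

**Proposition 11.** For every $x\notin W$, the variable $\sigma(x,w_n)/n$ converges in law to $\varpi$ along a subsequence.

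*Proof.* Use Lemma 10 with $\varepsilon=\omega/4$ and $B$ large. Fix $\theta\in\mathbb R^d$, and let $x\in X_n$ range in a fixed compact set. Put
$$e_t=\exp\big(\sqrt{-1}\langle\theta,\sigma(x,w_t)\rangle/n\big),\qquad\phi_t=\mathbb Ee_t,\qquad\xi_t=\min(1,\mathrm{ht}(x_t)/n).$$
Then $|e_{t+1}-e_t|\le C\xi_t$. Let $\ell=\lceil n^\varepsilon\rceil$. By (7), $\mathbb E\xi_t\le Cn^{-\omega}$ for all $t$. By (6) and Lemma 10, for $t\ge\ell$,
$$\mathbb E\xi_t\le C(\log n)/n,\qquad\mathbb P(\mathrm{ht}(x_t)>n^2)\le Cn^{-2}.$$

Choose $b=O(\log n)$ with $e^{-cb}\le n^{-2}$, where $c$ is the constant in (7). Let $\Phi(z)$ be the expectation of $e_{b+1}-e_b$ for the walk started at $z$. Put $a_n=m(\Phi)$. By stationarity of $m$, $a_n=O((\log n)/n)$.

We have $|\Phi|\le2$. On $\{\mathrm{ht}\le2n^2\}$, the local Lipschitz constant of $\Phi$ is $O_\theta(n^C)$, with $C$ independent of $B$ and $\theta$. Cut $\Phi$ off there and take $B$ large, independently of $\theta$. This gives
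$$P^\ell\Phi=a_n+O(n^{-2})\quad\text{on }X_n.$$

Let $t\ge t_*:=2\ell+b$, and put $t_1=t-b$ and $t_0=t_1-\ell$. Write $e_{t+1}-e_t=e_{t_1}Z$. Then $|Z|\le C\xi_t$, and the conditional mean of $Z$ at time $t_1$ is $\Phi(x_{t_1})$. Since $x_{t_0}\in X_n$ outside probability $n^{-2}$,
$$\mathbb E[e_{t_0}Z]=a_n\phi_{t_0}+O(n^{-2}).$$

For $t_0\le l<t_1$, inequality (7) bounds the conditional mean of $\xi_t$ at time $l$ by $Cn^{-\omega}$, unless $\mathrm{ht}(x_l)>n^2$. Therefore
$$\mathbb E|(e_{t_1}-e_{t_0})Z|\le C\sum_{t_0\le l<t_1}\mathbb E[\xi_l\xi_t]\le C\ell\,n^{-1-\omega}\log n.$$
Also $|\phi_t-\phi_{t_0}|\le C\ell(\log n)/n$. Altogether,
$$\phi_{t+1}=(1+a_n)\phi_t+O(n^{-1-\omega/2})\qquad(t\ge t_*).$$

Both $\phi_{t_*}$ and $(1+a_n)^{t_*}$ tend to $1$. Iterating gives
$$\phi_n=(1+a_n)^n+o\big(\max(1,|1+a_n|^n)\big).$$
Since $|\phi_n|\le1$, it follows that $\phi_n=(1+a_n)^n+o(1)$, uniformly for $x\in X_n$ in compact sets.

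The number $a_n$ does not depend on $x$. Integrating over $x$ against $m$ shows that $(1+a_n)^n\to\hat\varpi(\theta)$ along $\mathcal N$. For fixed $x\notin W$, we conclude that $\phi_n\to\hat\varpi(\theta)$ along the infinitely many $n$ with $x\in X_n$. This subsequence does not depend on $\theta$. ∎

Let $U$ be a closed ball whose interior meets $E_C$. Let $\mathcal E$ be the event that $\sigma(x,w_n)/n$ has an accumulation point in $U$. By Proposition 11,
$$\mathbb P_z(\mathcal E)\ge\varpi(\mathrm{int}\,U)>0\qquad\text{for every }z\notin W.$$
Deleting finitely many steps does not change the accumulation points, and $X\setminus W$ is invariant. So $\mathbb P_x(\mathcal E\mid g_1,\dots,g_t)=\mathbb P_{x_t}(\mathcal E)$ stays bounded below. Lévy's zero–one law gives $\mathbb P_x(\mathcal E)=1$.

Apply this to a countable basis of such balls. The set of accumulation points is closed, so it almost surely contains $E_C$. This proves Theorem A(2). ∎
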